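\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\udimB}{\overline{\dim}_B}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Interior of self-similar sets with progression structure]{Interior of self-similar and self-affine sets with arithmetic progression structure}
\author{Claude}
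\date{Autonomous unpublished manuscript}

\begin{abstract}
We study homogeneous self-similar sets on the line whose translations form a generalised arithmetic progression of rank $m$. We prove that if there are no exact overlaps and the number of maps is at least $C_m/|\lambda|$, where $\lambda$ is the contraction ratio, then the set contains an interval. This holds for every choice of the parameters, it is stable under perturbation, and it is optimal up to the constant $C_m$. It follows from a theorem on self-affine sets in $\R^d$ with arbitrary overlaps: full dimension implies non-empty interior once the sides of the progression are multiplied by a constant depending only on $m$. As an application, if $C$ is the Cantor set with digits $0,\dots,H$ in base $b$ and $H\geq 646\sqrt b$, then $C+tC$ contains an interval for every irrational $t$. We also determine, up to a factor depending only on the number of maps, how many copies of an arbitrary homogeneous attractor must be added to obtain an interior point.
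\end{abstract}

\maketitle

\section{Introduction and Statements}\label{sec:intro}

An \texttt{iterated function system (IFS)} on $\R^d$ is a finite indexed family $\mathcal I=\{f_a\}_{a\in I}$ of contractions. By Hutchinson \cite{Hutchinson}, exactly one non-empty compact set $K$ satisfies
$$K=\bigcup_{a\in I}f_a(K).$$
This set is the \texttt{attractor} of $\mathcal I$. The system has \texttt{no exact overlaps} if different finite words over $I$ always give different compositions. If $d=1$ and $f_a(x)=r_ax+c_a$ with $0<|r_a|<1$, then $K$ is a \texttt{self-similar set}, and the root $s$ of $\sum_a|r_a|^s=1$ is the \texttt{similarity dimension}. We write $\dim_H$ and $\udimB$ for the Hausdorff and the upper box-counting dimension.

A central aim of the theory is to determine the size of $K$ for every choice of the parameters, and not only for a typical one. Hochman \cite{Hochman} found the dimension under exponential separation. B\'ar\'any and Verma \cite{BaranyVerma} treated systems in which several maps share a fixed point, for parameters outside a set of co-dimension one, by computing the random walk entropy. Here the \texttt{random walk entropy} $h_{RW}$ of a probability vector $(p_a)_{a\in I}$ is the linear growth rate of the Shannon entropy of a composition of $n$ independent random maps. For the dimension, the aim has now been reached.

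\begin{theorem}[OpenAI \cite{OpenAI}, Kittle and Kogler \cite{KK}]\label{thm:EO}
The self-similar measure $\mu=\sum_ap_a\,\mu\circ f_a^{-1}$ on the line has dimension $\min\{1,h_{RW}/\chi\}$, where $\chi=-\sum_ap_a\log|r_a|$. In particular, if there are no exact overlaps, then $\dim_HK=\min\{1,s\}$.
\end{theorem}

When $s>1$, the dimension no longer tells us how large $K$ is, and the next question is the following.
\begin{equation}\label{eq:question}
\text{\emph{If $s>1$ and there are no exact overlaps, does $K$ contain an interval?}}
\end{equation}
The strict inequality is needed. For irrational $t$, the system with ratio $1/4$ and translations $0,1,t,1+t$ has $s=1$ and no exact overlaps, but its attractor has zero Lebesgue measure; see Kenyon \cite{Kenyon} and Lagarias and Wang \cite{LagariasWang}.

Most of what is known about \eqref{eq:question} concerns typical parameters. Shmerkin and Solomyak \cite{ShmerkinSolomyak}, and Saglietti, Shmerkin and Solomyak \cite{SSS}, obtained absolutely continuous self-similar measures, and hence positive Lebesgue measure, for almost all parameters with $s>1$. Peres and Schlag \cite{PeresSchlag} obtained intervals for almost all parameters under transversality, with the threshold $2$ in place of $1$; see Feng and Feng \cite{FengFeng} for typical self-affine sets. Takahashi \cite{Takahashi1,Takahashi2} produced intervals after a small perturbation of the system, by the method of Moreira and Yoccoz \cite{MoreiraYoccoz}. Very recently, absolute continuity has also been established for large classes of Bernoulli convolutions with algebraic parameter \cite{Rational,Algebraic}.

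There is a reason why these methods do not reach all parameters. Simon and V\'ag\'o \cite{SimonVago} found families of projections of self-similar carpets, with $s>1$, in which the natural measure is singular for a dense $G_\delta$ set of directions. Most of these directions have no exact overlaps. The classical tool that does apply to all parameters is the gap lemma of Newhouse \cite{Newhouse}, but it only works far above the threshold $s=1$; see Section~\ref{sec:missing}.

In this paper, we consider systems whose translations form a generalised arithmetic progression. Let $A$ be an invertible $d\times d$ real matrix with $\|A\|<1$, let $v_1,\dots,v_m\in\R^d$, and let $\bH=(H_1,\dots,H_m)$ be a vector of non-negative integers. We put
\begin{equation}\label{eq:mainIFS}
\cS_{\bH}=\Big\{f_z(x)=Ax+\sum_{i=1}^mz_iv_i:\ z\in\Z^m,\ 0\leq z_i\leq H_i\Big\},
\end{equation}
and we denote its attractor by $K_{\bH}$. The system is indexed by $z$, so it has $\#\cS_{\bH}=\prod_i(H_i+1)$ maps. The interior that we construct is robust in the following sense.

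\begin{definition}\label{def:stable}
An IFS $\{f_a\}_{a\in I}$ on $\R^d$ has \texttt{stable interior} if there are an open ball $U$, a compact set $Y$ and $\delta>0$ with the following property. Whenever $\{h_a\}_{a\in I}$ is an IFS with $\sup_Y|h_a-f_a|<\delta$ for all $a\in I$, its attractor contains $U$.
\end{definition}

The maps $h_a$ need not be affine, and they are perturbed independently of each other. Throughout the paper, let
$$k_m=2\lceil114\,m^{3/2}\rceil\leq230\,m^{3/2}.$$
Our main result on the line is the following.

\begin{theorem}\label{thm:line}
Let $d=1$ and $A=\lambda$, where $0<|\lambda|<1$. If $\cS_{\bH}$ has no exact overlaps and
\begin{equation}\label{eq:threshold}
|\lambda|\cdot\#\cS_{\bH}\geq k_m^{\,m},
\end{equation}
then $\cS_{\bH}$ has stable interior. In particular, $K_{\bH}$ contains an interval.
\end{theorem}

The condition $|\lambda|\cdot\#\cS_{\bH}\geq1$ is necessary for positive measure, so \eqref{eq:threshold} is optimal up to the constant. In terms of the similarity dimension, it reads
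$$s\geq1+\frac{m\log k_m}{\log(1/|\lambda|)},$$
and the right-hand side tends to $1$ as $\lambda\to0$. There is no exceptional set, and there is no Diophantine or separation condition on $\lambda$ or on the $v_i$.

We deduce Theorem~\ref{thm:line} from Theorem~\ref{thm:EO} and the next result, which holds in every dimension and allows arbitrary overlaps.

\begin{theorem}\label{thm:main}
Let $\cS_{\bH}$ be any system of the form \eqref{eq:mainIFS}. If $\udimB K_{\bH}=d$, or merely
\begin{equation}\label{eq:gap}
\udimB K_{\bH}>d-\min\Big\{1,\frac{\log2}{\log\|A^{-1}\|}\Big\},
\end{equation}
then $\cS_{k_m\bH}$ has stable interior.
\end{theorem}

The set $K_{k_m\bH}$ is the arithmetic sum of $k_m$ copies of $K_{\bH}$. The point of the theorem is that $k_m$ does not depend on $d$, $A$, $\bH$ or the vectors $v_i$. The example following \eqref{eq:question} shows that $k_m$ cannot be replaced by $1$.

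We do not settle \eqref{eq:question} in full. Our proof uses the progression structure and loses a constant factor. It says nothing about general translations with $s$ close to $1$, or about the range $1<|\lambda|\cdot\#\cS_{\bH}<k_m^{\,m}$. We have not tried to optimise $k_m$.

\section{Applications and discussion}

We will use three immediate consequences of Definition~\ref{def:stable}. Stable interior is preserved when maps are added to the system, and when the system is conjugated by a translation. It is also an open condition on the parameters $A,v_1,\dots,v_m$.

\subsection{Sums of missing-digit Cantor sets}\label{sec:missing}
For $\lambda\in(0,1)$ and an integer $H\geq1$, let
$$C_{\lambda,H}=\Big\{\sum_{j\geq0}z_j\lambda^j:\ z_j\in\{0,1,\dots,H\}\Big\}.$$
This is an interval if $\lambda(H+1)\geq1$, and a Cantor set otherwise. In the second case $H\lambda/(1-\lambda)<1$, so by looking at the lowest non-zero term we see that
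\begin{equation}\label{eq:noroot}
P(\lambda)\neq0\ \text{ for every non-zero }P\in\Z[x]\text{ with coefficients in }[-H,H].
\end{equation}

\begin{theorem}\label{thm:sum}
Let $C_{\lambda,H}$ and $C_{\lambda,H'}$ be Cantor sets with $\lambda(H+1)(H'+1)\geq646^2$. Then there is a closed countable set $E\subset\Q(\lambda)$ such that $C_{\lambda,H}+tC_{\lambda,H'}$ contains an interval for every $t\in\R\setminus E$.
\end{theorem}

\begin{proof}
The sum is the attractor of \eqref{eq:mainIFS} with $v_1=1$, $v_2=t$ and $\bH=(H,H')$. Let $E$ be the set of $t$ for which this system does not have stable interior. This set is closed. An exact overlap gives a relation $P(\lambda)+tQ(\lambda)=0$, where $P$ and $Q$ are integer polynomials, not both zero, with coefficients bounded by $H$ and $H'$ respectively. By \eqref{eq:noroot}, this forces $t\in\Q(\lambda)$. Since $k_2=646$, Theorem~\ref{thm:line} gives $E\subset\Q(\lambda)$.
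\end{proof}

\begin{example}
Let $b$ be an integer and let $C=C_{1/b,H}$. If $H\geq646\sqrt b$, then $C+tC$ contains an interval for every irrational $t$. Equivalently, every projection of $C\times C$ in a direction of irrational slope has non-empty interior. If $H+1<\sqrt b$, then all projections have zero length. For comparison, the Cantor set $C$ has thickness $H/(b-1-H)$, so the gap lemma requires $H\geq(b-1)/2$.

The set $E$ can be infinite and can have accumulation points. Indeed, if $3H+1<b$ and $t=1+b^{-n}$ with $n\geq1$, then $C+tC$ is contained in the null set $C_{1/b,3H}$.
\end{example}

\subsection{Arithmetic sums of arbitrary homogeneous attractors}
Now we drop the progression structure. Let $K$ be the attractor of $\{Ax+c_0,\dots,Ax+c_m\}$, where $c_0,\dots,c_m\in\R^d$ are arbitrary, and let $\oplus_nK=K+\dots+K$ with $n$ summands. Let $n_{\rm dim}$ be the least $n$ with $\udimB(\oplus_nK)=d$, and let $n_{\rm int}$ be the least $n$ for which $\oplus_nK$ has non-empty interior. Upper bounds for $n_{\rm int}$ based on notions of thickness were given by Cabrelli, Hare and Molter \cite{CHM}, Astels \cite{Astels}, and Feng and Wu \cite{FengWu}. On the line, for fixed translations and small ratio $\lambda$, these bounds have order at least $1/\lambda$.

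\begin{theorem}\label{thm:summands}
For every such attractor,
$$n_{\rm dim}\leq n_{\rm int}\leq mk_m\,n_{\rm dim}.$$
If $d=1$, $A=\lambda\in(0,1)$ and $c_1-c_0,\dots,c_m-c_0$ are linearly independent over $\Q(\lambda)$, then
$$\lambda^{-1/m}-1\leq n_{\rm int}\leq mk_m\,\lambda^{-1/m}.$$
\end{theorem}

\begin{proof}
After a translation we may assume that $c_0=0$. Put $v_i=c_i$ and $\mathbf 1=(1,\dots,1)$. The set $\oplus_nK$ is the attractor of the maps $f_z$ with $z_i\geq0$ and $\sum_iz_i\leq n$. Hence
\begin{equation}\label{eq:sandwich}
\oplus_nK\subset K_{n\mathbf 1}\subset\oplus_{mn}K,
\end{equation}
and the first claim follows from Theorem~\ref{thm:main}.

For the second claim, note that $K_{n\mathbf 1}$ is a null set if $\lambda(n+1)^m<1$. This gives the lower bound. Next let $H=\lceil\lambda^{-1/m}\rceil-1$. If $\lambda(H+1)\geq1$, then $K_{H\mathbf 1}$ contains the interval $v_1C_{\lambda,H}$. Otherwise $\cS_{H\mathbf 1}$ has no exact overlaps, by linear independence and \eqref{eq:noroot}, and Theorem~\ref{thm:EO} applies. In both cases $\dim_HK_{H\mathbf 1}=1$. Theorem~\ref{thm:main} and \eqref{eq:sandwich} now give $n_{\rm int}\leq mk_mH$.
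\end{proof}

\subsection{Diagonal self-affine sets}
Theorem~\ref{thm:main} turns any dimension formula for the systems \eqref{eq:mainIFS} into a statement about the interior. We give one example.

\begin{theorem}\label{thm:diagonal}
Let $A=\mathrm{diag}(\lambda_1,\dots,\lambda_d)$, where $|\lambda_1|,\dots,|\lambda_d|$ are distinct. Suppose that none of the $d$ systems induced by $\cS_{\bH}$ on the coordinate axes has exact overlaps. If $|\det A|\cdot\#\cS_{\bH}\geq k_m^{\,m}$, then $\cS_{\bH}$ has stable interior.
\end{theorem}

\begin{proof}
Let $H_i'=\lfloor H_i/k_m\rfloor$. Then $H_i'+1\geq(H_i+1)/k_m$, so $|\det A|\cdot\#\cS_{\bH'}\geq1$. Hence the self-affine measure of $\cS_{\bH'}$ with equal weights has Lyapunov dimension at least $d$. Rapaport \cite[Theorem~1.2]{Rapaport} proved that, for a homogeneous diagonal system with distinct exponents and no exact overlaps in any coordinate, the dimension of a self-affine measure is the minimum of $d$ and its Lyapunov dimension. Thus $\dim_HK_{\bH'}=d$. By Theorem~\ref{thm:main}, the subsystem $\cS_{k_m\bH'}$ of $\cS_{\bH}$ has stable interior.
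\end{proof}

\subsection{Outline of the argument}
To represent a point $x$, we need bounded integers $z_{j,i}$ with $x=\sum_{j,i}z_{j,i}A^jv_i$. Bounded real solutions are easy to find. The task is to round one of them to integers without changing the sum. Rounding the digits in the order $j=0,1,2,\dots$ can create very large errors, for instance when $v_2/v_1$ is close to a rational number with small denominator. We therefore allow ourselves first to make certain integer linear combinations of the digits integral, where a combination may involve many values of $j$.

These combinations are chosen in Section~\ref{sec:reduction} by a greedy procedure. Whenever a combination that is due next is expensive to round, we move it forward in the order. If the procedure never stops, then its first $n$ steps yield $n$ independent expensive combinations that involve only the first $n$ digit positions. A volume estimate then shows that $K_{\bH}$ violates \eqref{eq:gap}. If it stops, then shift invariance gives an order in which every step, after finitely many initial ones, is cheap in $\ell^2$. The initial steps cost nothing when $x$ is close to $0$.

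It remains to turn the $\ell^2$ bound for each step into an $\ell^\infty$ bound for the accumulated error, uniformly in the number of steps. This is a problem of Koml\'os type. The Koml\'os conjecture was recently proved by Guo, Fang and Lu \cite{GFL}, and Karingula and Lovett \cite{KL} found an elementary proof. In Section~\ref{sec:rounding}, we adapt the argument of \cite{KL} so that each step may depend arbitrarily on the earlier ones. This freedom also lets us absorb nonlinear perturbations of the maps. The proofs are completed in Section~\ref{sec:interior}.

Rounding along a flag of subspaces goes back to Babai \cite{Babai}, and the link between vector balancing and lattice coverings appears in Banaszczyk and Szarek \cite{BanaszczykSzarek}. The comparison of coverings with volume obstructions is in the spirit of Kannan and Lov\'asz \cite{KannanLovasz}. The greedy procedure was suggested by Langton's semistable reduction of vector bundles \cite{Langton}. The only result that the proof of Theorem~\ref{thm:main} quotes, apart from textbook facts, is Theorem~\ref{thm:transference} below.

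\section{Preliminaries}\label{sec:prelim}

\subsection{Sequence space}
Until the end of Section~\ref{sec:construction}, we assume that $H_i\geq1$ for every $i$ and that
\begin{equation}\label{eq:span}
\text{the vectors }A^jv_i\ (j\geq0,\ 1\leq i\leq m)\text{ span }\R^d.
\end{equation}
We write $B$ for the closed unit ball of $\R^d$ and $\cL^n$ for Lebesgue measure on $\R^n$.

Let $\cH$ be the real Hilbert space of square-summable sequences $y=(y_j)_{j\geq0}$ with $y_j=(y_{j,1},\dots,y_{j,m})\in\R^m$. Its norm is denoted by $\|y\|$, and $\|y\|_\infty=\sup_{j,i}|y_{j,i}|$. Let $\sigma$ be the left shift on $\cH$ and let $\tau=\sigma^*$ be the right shift. We think of $y_{j,i}$ as the normalised digit $z_{j,i}/H_i$. Accordingly, let $V\colon\R^m\to\R^d$ be the linear map with columns $H_1v_1,\dots,H_mv_m$, and define the \texttt{natural projection}
$$\Pi y=\sum_{j\geq0}A^jVy_j.$$
With $M=\sqrt m\,\|V\|/(1-\|A\|)$, we have
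\begin{equation}\label{eq:Pi}
|\Pi y|\leq M\|y\|_\infty,\qquad\Pi y=Vy_0+A\Pi\sigma y,\qquad\Pi\tau=A\Pi.
\end{equation}
By \eqref{eq:span}, $\Pi$ is onto. So its adjoint $\Pi^*\xi=\big(V^{T}(A^{T})^j\xi\big)_{j\geq0}$ is injective. We put
$$\cR=\Pi^*\R^d=(\ker\Pi)^\perp.$$

Let $\cE_n$ be the space of sequences that vanish for $j\geq n$, let $\cE=\bigcup_n\cE_n$, and let
$$\Gamma=\{\gamma\in\cE:\ \gamma_{j,i}\in H_i\Z\text{ for all }j,i\}.$$
Thus $\langle\gamma,y\rangle\in\Z$ for all $\gamma\in\Gamma\cap\cE_n$ if and only if $H_iy_{j,i}\in\Z$ for all $j<n$ and all $i$.

\begin{lemma}\label{lem:shift}
We have $\cE\cap\cR=\{0\}$. Moreover, for every finite-dimensional subspace $W\subset\cE$ and every $y\in\cH$,
$$\dist(y,\sigma^{-1}W+\cR)=\dist(\sigma y,W+\cR),$$
where $\sigma^{-1}W$ is the full preimage of $W$.
\end{lemma}

\begin{proof}
We have $\sigma\Pi^*=\Pi^*A^{T}$. If $\Pi^*\xi\in\cE_n$, then $\Pi^*(A^{T})^n\xi=0$, and so $\xi=0$. Since $A$ is invertible, we also get $\sigma\cR=\cR$. Therefore $\sigma^{-1}W+\cR=\sigma^{-1}(W+\cR)$. This space consists of the sequences whose zeroth term is arbitrary and whose remaining terms form an element of $W+\cR$. The formula follows.
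\end{proof}

\begin{definition}\label{def:admissible}
A finite-dimensional subspace $W\subset\cE$ is \texttt{admissible} if it is spanned by elements of $\Gamma$ and $\sigma W\subset W$. Let
$$\rho=\frac1{9\sqrt m}.$$
An admissible subspace $W$ is \texttt{reduced} if
$$\dist(\gamma,W+\cR)\geq\rho\quad\text{for every }\gamma\in\Gamma\setminus W\text{ with }\sigma\gamma\in W.$$
\end{definition}

The zero subspace is admissible. If $W$ is admissible, then $\sigma^{-1}W=\cE_1\oplus\tau W$ is admissible, it contains $W$, and its dimension is $\dim W+m$.

\subsection{Lattices}
For a lattice $\Lambda$ of full rank in a Euclidean space $U$, the \texttt{dual lattice} is $\Lambda^*=\{g\in U:\langle g,\gamma\rangle\in\Z\text{ for all }\gamma\in\Lambda\}$.

\begin{theorem}[Banaszczyk {\cite[Theorem~2.1]{Banaszczyk}}]\label{thm:transference}
Let $\Lambda$ be a lattice of full rank in an $m$-dimensional Euclidean space. If every non-zero vector of $\Lambda$ has length at least $r>0$, then $\Lambda^*$ contains $m$ linearly independent vectors of length at most $m/r$.
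\end{theorem}

\section{Adaptive rounding}\label{sec:rounding}

In this section we prove the following variant of the Koml\'os bound. A function on $\R^0$ is understood to be a constant.

\begin{proposition}\label{prop:rounding}
Let $\beta>0$ and let $b_1,\dots,b_n\in\cH$ have norm at most $\beta$. Let $\alpha_l\colon\R^{l-1}\to\R$, $1\leq l\leq n$, be arbitrary functions. Then there are real numbers $a_1,\dots,a_n$ such that
$$a_l\in\alpha_l(a_1,\dots,a_{l-1})+\Z\quad\text{for every }l,\qquad\text{and}\qquad\Big\|\sum_{l=1}^na_lb_l\Big\|_\infty\leq4\pi\beta.$$
\end{proposition}

The splitting into a maximum and a minimum in the next lemma is due to Karingula and Lovett \cite{KL}. The use of a nearly translation-invariant product density is taken from \cite{GFL,KL}, who build on work of Smirnov and Vershynin. What we add is the observation that the induction step leaves a whole interval of values for the last coefficient.

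\begin{lemma}\label{lem:split}
Let $\Omega$ be a finite set. For $\omega\in\Omega$, let $\phi_\omega\geq0$ be an integrable function on $\R^N$ that vanishes outside a compact convex set $G_\omega$. Put $p_\omega=\int\phi_\omega$ and $\bar x=\sum_\omega\int x\phi_\omega(x)\,dx$, and suppose that $p_\omega>0$ and $\sum_\omega p_\omega=1$. Let $u_1,\dots,u_n\in\R^N$ satisfy
\begin{equation}\label{eq:TV}
\sum_{\omega\in\Omega}\|\phi_\omega(\cdot+u_l)-\phi_\omega\|_{L^1}\leq1\quad\text{for every }l,
\end{equation}
and let $\eta_l\colon\R^{l-1}\to\R$ be arbitrary functions. Then there are points $x_\omega\in G_\omega$ and numbers $s_l\in\eta_l(s_1,\dots,s_{l-1})+\frac14\Z$ with $|s_l|\leq\frac12$ such that
$$\sum_{\omega\in\Omega}p_\omega x_\omega=\bar x+\sum_{l=1}^ns_lu_l.$$
\end{lemma}

\begin{proof}
We use induction on $n$, for all families $(\phi_\omega,G_\omega)$ at once. For $n=0$, let $x_\omega$ be the barycentre of $\phi_\omega$.

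Let $n\geq1$ and write $u=u_n$. Define
\begin{align*}
\phi_{\omega0}(x)&=\tfrac12\max\{\phi_\omega(x),\phi_\omega(x+u)\},&G_{\omega0}&=G_\omega-[0,1]u,\\
\phi_{\omega1}(x)&=\tfrac12\min\{\phi_\omega(x),\phi_\omega(x+u)\},&G_{\omega1}&=G_\omega\cap(G_\omega-u).
\end{align*}
Each new function vanishes outside the corresponding compact convex set. Denote the integrals by $p_{\omega0}$ and $p_{\omega1}$. Functions with integral zero are discarded, and their terms are omitted below. Since $\phi_{\omega0}+\phi_{\omega1}=\frac12\big(\phi_\omega+\phi_\omega(\cdot+u)\big)$, we have $p_{\omega0}+p_{\omega1}=p_\omega$, and the new family has barycentre $\bar x-u/2$. By \eqref{eq:TV},
$$q:=\sum_\omega p_{\omega1}=\frac12\Big(1-\frac12\sum_\omega\|\phi_\omega(\cdot+u)-\phi_\omega\|_{L^1}\Big)\geq\frac14.$$
For real numbers $a,b,a',b'$ we have
$$|\max\{a,b\}-\max\{a',b'\}|+|\min\{a,b\}-\min\{a',b'\}|\leq|a-a'|+|b-b'|.$$
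Hence the new family satisfies \eqref{eq:TV} for $u_1,\dots,u_{n-1}$. The induction hypothesis gives numbers $s_1,\dots,s_{n-1}$ of the required form, and points $x_{\omega0}\in G_{\omega0}$ and $x_{\omega1}\in G_{\omega1}$, such that
$$\sum_\omega(p_{\omega0}x_{\omega0}+p_{\omega1}x_{\omega1})=\bar x-\frac u2+\sum_{l<n}s_lu_l.$$

Choose $\theta_\omega\in[0,1]$ with $x_{\omega0}+\theta_\omega u\in G_\omega$. Both $x_{\omega1}$ and $x_{\omega1}+u$ lie in $G_\omega$. So, by convexity, for every $\theta\in[0,1]$ the point
$$x_\omega=\frac{p_{\omega0}(x_{\omega0}+\theta_\omega u)+p_{\omega1}(x_{\omega1}+\theta u)}{p_\omega}$$
lies in $G_\omega$. These points satisfy the required identity with
$$s_n=-\frac12+\sum_\omega p_{\omega0}\theta_\omega+q\theta.$$
As $\theta$ runs over $[0,1]$, the number $s_n$ runs over a closed subinterval of $[-\frac12,\frac12]$ of length $q\geq\frac14$. This interval meets $\eta_n(s_1,\dots,s_{n-1})+\frac14\Z$, which finishes the induction.
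\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rounding}]
First suppose that the vectors $b_l$ are supported on a set of $N$ coordinates, and regard them as elements of $\R^N$. Let $R=4\pi\beta$. Let $\psi(t)=R^{-1/2}\cos\frac{\pi t}{2R}$ for $|t|\leq R$, and let $\psi(t)=0$ otherwise. Then
$$\int\psi^2=1,\qquad\int\psi\psi'=0,\qquad\int(\psi')^2=\frac{\pi^2}{4R^2}.$$
Hence the Lipschitz function $F(x)=\prod_{k=1}^N\psi(x_k)$ satisfies $\|F\|_{L^2}=1$ and $\|u\cdot\nabla F\|_{L^2}=\frac{\pi|u|}{2R}$ for every $u\in\R^N$. By the Cauchy--Schwarz inequality,
$$\|F^2(\cdot+u)-F^2\|_{L^1}\leq2\|F(\cdot+u)-F\|_{L^2}\leq2\|u\cdot\nabla F\|_{L^2}=\frac{\pi|u|}R.$$
We apply Lemma~\ref{lem:split} to the single function $\phi=F^2$, whose barycentre is $0$, with $G=[-R,R]^N$, $u_l=4b_l$ and $\eta_l(s)=\alpha_l(4s)/4$. The numbers $a_l=4s_l$ have the required properties, and in addition $|a_l|\leq2$.

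In general, enumerate the coordinates of $\cH$ and apply this to the restrictions of the $b_l$ to the first $N$ coordinates. There are at most $5^n$ sequences $(a_l)$ with $a_l\in\alpha_l(a_1,\dots,a_{l-1})+\Z$ and $|a_l|\leq2$. One of them works for infinitely many $N$, and this sequence proves the proposition.
\end{proof}

\section{Existence of a reduced subspace}\label{sec:reduction}

Here we show that if there is no reduced subspace, then the attractor is small.

\begin{proposition}\label{prop:reduction}
Suppose that no admissible subspace is reduced. Then there is a constant $C$ such that $\cL^d(K_{\bH}+A^nB)\leq C2^{-n}$ for all $n\geq d$. Consequently,
$$\udimB K_{\bH}\leq d-\frac{\log2}{\log\|A^{-1}\|}.$$
\end{proposition}

\begin{proof}
\emph{Step 1: the greedy procedure.} Let $W_0=\{0\}$. Suppose that an admissible subspace $W_{l-1}\subset\cE_{l-1}$ has been constructed. It is not reduced, so there is $\gamma_l\in\Gamma\setminus W_{l-1}$ with
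$$\sigma\gamma_l\in W_{l-1}\quad\text{and}\quad\dist(\gamma_l,W_{l-1}+\cR)<\rho.$$
Then $W_l=W_{l-1}+\R\gamma_l$ is admissible and is contained in $\cE_l$. In this way we obtain linearly independent vectors $\gamma_1,\gamma_2,\dots$ such that
\begin{equation}\label{eq:support}
\gamma_1,\dots,\gamma_n\in\Gamma\cap\cE_n\quad\text{for every }n.
\end{equation}

Fix $n\geq d$ and define $\Psi\colon\cH\to\R^n$ by $\Psi y=(\langle\gamma_l,y\rangle)_{l=1}^n$. Let $P$ be the orthogonal projection onto $\ker\Pi=\cR^\perp$. On $\ker\Pi$ we may replace $\gamma_l$ by $P\gamma_l$ in the definition of $\Psi$. The Gram determinant of $P\gamma_1,\dots,P\gamma_n$ equals $\prod_{l\leq n}\dist(\gamma_l,W_{l-1}+\cR)^2\leq\rho^{2n}$. The unit ball of $\R^n$ has volume at most $(2\pi e/n)^{n/2}$. Therefore, for $r>0$, the ellipsoid $D_r=\{\Psi w:w\in\ker\Pi,\ \|w\|\leq r\}$ satisfies
\begin{equation}\label{eq:ellipsoid}
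\cL^n(D_r)\leq\rho^n\Big(\frac{2\pi e\,r^2}n\Big)^{n/2}.
\end{equation}

\emph{Step 2: a random sequence.} Let $L\geq1$ be an integer, and let $X\in\cE_n$ be a random sequence with independent entries. We take $X_{j,i}$ to be uniform on $[-L,L]$ for $j<d$, and uniform on $[0,1]$ for $d\leq j<n$. All these entries are uniform modulo $1$. The $\gamma_l$ are linearly independent integer vectors in $\cE_n$, so every non-trivial character of $\R^n/\Z^n$ has mean zero at $\Psi X$. Thus
\begin{equation}\label{eq:uniform}
\Psi X\text{ is uniformly distributed modulo }\Z^n.
\end{equation}

By \eqref{eq:span} and the Cayley--Hamilton theorem, $\Pi$ maps $\cE_d$ onto $\R^d$. So, given any bounded subset of $\R^d$, the density of $\sum_{j<d}A^jVX_j$ is bounded away from zero on it once $L$ is large enough. The remaining part $\sum_{d\leq j<n}A^jVX_j$ of $\Pi X$ is independent of the first part and has norm at most $M$. Hence we can fix $L$ and $c_1>0$, both independent of $n$, such that the density of $\Pi X$ is at least $c_1$ on $K_{\bH}+B$. Since $A^nB\subset B$, we get
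\begin{equation}\label{eq:density}
c_1\,\cL^d(K_{\bH}+A^nB)\leq\mathbb P(\Pi X\in K_{\bH}+A^nB).
\end{equation}

\emph{Step 3: the volume estimate.} Suppose that $\Pi X\in K_{\bH}+A^nB$. Then
$$\Pi X=\sum_{j<n}A^jVy_j+A^nx',$$
where $x'\in K_{\bH}+B$, $y_j\in[0,1]^m$ and $H_iy_{j,i}\in\Z$. Fix a linear map $T_0\colon\R^d\to\cH$ with $\Pi T_0=\mathrm{Id}$, and let
$$y=(y_0,\dots,y_{n-1},0,0,\dots)+\tau^nT_0x'.$$
Then $X-y\in\ker\Pi$ by \eqref{eq:Pi}, and $\Psi y\in\Z^n$ by \eqref{eq:support}. Furthermore,
$$\|X-y\|^2\leq md(L+1)^2+m(n-d)+\|T_0x'\|^2\leq mn+c_2,$$
where $c_2$ is a constant independent of $n$. It follows that $\Psi X\in D_r+\Z^n$ with $r^2=mn+c_2$. By \eqref{eq:uniform} and \eqref{eq:ellipsoid},
$$\mathbb P(\Pi X\in K_{\bH}+A^nB)\leq\big(\rho\sqrt{2\pi em}\,\big)^n\Big(1+\frac{c_2}{mn}\Big)^{n/2}\leq e^{c_2}2^{-n},$$
because $\rho\sqrt{2\pi em}=\sqrt{2\pi e}/9<1/2$. Together with \eqref{eq:density}, this proves the first claim.

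Finally, $A^nB$ contains the ball of radius $\|A^{-1}\|^{-n}$ centred at $0$. So the $r$-neighbourhood of $K_{\bH}$ has measure $O\big(r^{\log2/\log\|A^{-1}\|}\big)$ as $r\to0$, which gives the bound on the dimension.
\end{proof}

\section{Interior of the attractor}\label{sec:interior}

\subsection{The flag generated by a reduced subspace}
In this subsection and the next, $W$ is a fixed reduced subspace. For $j\geq0$, let
$$W^j=\sigma^{-j}W\qquad\text{and}\qquad\Gamma^j=\Gamma\cap W^j.$$
The spaces $W^j$ are admissible and increasing, $\dim W^{j+1}=\dim W^j+m$, and $\cE_j\subset W^j$. We say that $y\in\cH$ is \texttt{$j$-integral} if $\langle\gamma,y\rangle\in\Z$ for all $\gamma\in\Gamma^j$. In that case $H_iy_{l,i}\in\Z$ for all $l<j$ and all $i$.

Let $U_j$ be the orthogonal complement of $W^j+\cR$ in $W^{j+1}+\cR$. It has dimension $m$, because $\cE\cap\cR=\{0\}$. Every $g\in U_j$ is orthogonal to $\cE_j$ and to $\cR$. So $g$ vanishes at the positions $0,\dots,j-1$, and $0=\Pi g=A^l\Pi\sigma^lg$ for $l\leq j$. Hence
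\begin{equation}\label{eq:invisible}
g_0=\dots=g_{j-1}=0\quad\text{and}\quad\Pi\sigma^lg=0\qquad(g\in U_j,\ 0\leq l\leq j).
\end{equation}

\begin{lemma}\label{lem:step}
For every $j\geq0$, the space $U_j$ has a basis $b_{j,1},\dots,b_{j,m}$ with $\|b_{j,i}\|\leq9m^{3/2}$ and with the following property. For every $j$-integral $y$ there is $\alpha_j(y)\in\R^m$ such that $y+\sum_ia_ib_{j,i}$ is $(j+1)$-integral whenever $(a_1,\dots,a_m)\in\alpha_j(y)+\Z^m$.
\end{lemma}

\begin{proof}
The group $\Gamma^{j+1}$ is a lattice of full rank in $W^{j+1}$, and $\Gamma^{j+1}/\Gamma^j$ is torsion-free of rank $m$. Choose $\zeta_1,\dots,\zeta_m\in\Gamma^{j+1}$ whose classes form a basis of this quotient. Let $Q$ be the orthogonal projection onto $U_j$. For $\gamma\in W^{j+1}$ we have $\|Q\gamma\|=\dist(\gamma,W^j+\cR)$, and this vanishes exactly when $\gamma\in W^j$. Hence $\Lambda=Q\Gamma^{j+1}$ is a lattice of full rank in $U_j$, with basis $Q\zeta_1,\dots,Q\zeta_m$.

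Let $\gamma\in\Gamma^{j+1}\setminus W^j$. Then $\sigma^j\gamma\in\Gamma\setminus W$ and $\sigma^{j+1}\gamma\in W$. Applying Lemma~\ref{lem:shift} $j$ times and using that $W$ is reduced, we get
$$\|Q\gamma\|=\dist(\gamma,W^j+\cR)=\dist(\sigma^j\gamma,W+\cR)\geq\rho.$$
By Theorem~\ref{thm:transference}, the lattice $\Lambda^*\subset U_j$ contains linearly independent vectors $b_{j,1},\dots,b_{j,m}$ of norm at most $m/\rho=9m^{3/2}$. They satisfy $\langle\gamma,b_{j,i}\rangle=\langle Q\gamma,b_{j,i}\rangle\in\Z$ for all $\gamma\in\Gamma^{j+1}$.

Now let $y$ be $j$-integral. There is a unique $g\in U_j$ with $\langle Q\zeta_i,g\rangle=-\langle\zeta_i,y\rangle$ for all $i$. Since $g\perp W^j$, the sequence $y+g$ is $(j+1)$-integral. It remains so when an integer combination of the $b_{j,i}$ is added. We let $\alpha_j(y)$ be the coordinate vector of $g$ in the basis $b_{j,1},\dots,b_{j,m}$.
\end{proof}

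\subsection{Construction of the digits}\label{sec:construction}
Let $\kappa=k_m/2=\lceil114\,m^{3/2}\rceil$ and
$$I=\{z\in\Z^m:|z_i|\leq\kappa H_i\text{ for all }i\}.$$
We use the notation $f_z(x)=Ax+\sum_iz_iv_i$ for all $z\in\Z^m$.

\begin{proposition}\label{prop:interior}
If a reduced subspace exists, then $\{f_z\}_{z\in I}$ has stable interior.
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} The sum $W+\cR$ is direct and $\Pi^*$ is injective. So for every $x\in\R^d$ there is a unique $Tx\in W+\cR$ such that
$$\langle Tx,w+\Pi^*\xi\rangle=\langle x,\xi\rangle\quad\text{for all }w\in W,\ \xi\in\R^d.$$
The map $T$ is linear, $Tx\perp W$ and $\Pi Tx=x$. Since $\sigma^jW^j\subset W$, we also have
\begin{equation}\label{eq:Tperp}
\tau^jTx\perp W^j\quad\text{for every }j\geq0.
\end{equation}
The elements of $W+\cR$ decay exponentially, so $M_T=\sum_{j\geq0}\sup_{x\in B}|(Tx)_j|$ is finite. Choose $\varepsilon\in(0,1]$ with $M_T\varepsilon\leq1/2$, and put
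$$r_0=M\kappa+\frac1{1-\|A\|},\qquad Y=\varepsilon B+\bigcup_{z\in I}f_z^{-1}(r_0B),\qquad\delta=\frac{\varepsilon}{\|A^{-1}\|}.$$
Let $\{h_z\}_{z\in I}$ be an IFS with $\sup_Y|h_z-f_z|<\delta$ for all $z\in I$, and let $K'$ be its attractor. We will show that $\varepsilon B\subset K'$.

Let $z\in I$ and $x\in r_0B$. The continuous map $e\mapsto-A^{-1}(h_z-f_z)\big(f_z^{-1}(x)+e\big)$ sends $\varepsilon B$ into itself. By Brouwer's theorem, it has a fixed point. We choose one and call it $e(z,x)$. Then
\begin{equation}\label{eq:preimage}
h_z\big(f_z^{-1}(x)+e(z,x)\big)=x\qquad(z\in I,\ x\in r_0B).
\end{equation}
For all other pairs $(z,x)\in\Z^m\times\R^d$, we put $e(z,x)=0$. Thus $|e(z,x)|\leq\varepsilon$ in every case.

\emph{Step 2: the recursion.} Fix $x_0\in\varepsilon B$ and $n\geq1$. We construct $y^{(j)}\in\cH$ and $x_j\in\R^d$, for $0\leq j\leq n$, such that
\begin{equation}\label{eq:invariant}
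y^{(j)}\text{ is $j$-integral}\qquad\text{and}\qquad\Pi\sigma^jy^{(j)}=x_j.
\end{equation}
We start with $e_0=x_0$ and $y^{(0)}=Te_0$. This sequence is $0$-integral because it is orthogonal to $W$.

Suppose that \eqref{eq:invariant} holds for some $j<n$. Take a vector
\begin{equation}\label{eq:choice}
(a_{j,1},\dots,a_{j,m})\in\alpha_j(y^{(j)})+\Z^m,
\end{equation}
to be specified in Step 3, and let
$$g^{(j)}=\sum_{i=1}^ma_{j,i}b_{j,i},\qquad w=y^{(j)}+g^{(j)}.$$
By Lemma~\ref{lem:step}, $w$ is $(j+1)$-integral. Hence $z_j:=(H_iw_{j,i})_{i=1}^m$ belongs to $\Z^m$. By \eqref{eq:invisible} and \eqref{eq:Pi},
$$x_j=\Pi\sigma^jw=Vw_j+A\Pi\sigma^{j+1}w=f_{z_j}(\Pi\sigma^{j+1}w).$$
We define
$$e_{j+1}=e(z_j,x_j),\qquad x_{j+1}=f_{z_j}^{-1}(x_j)+e_{j+1},\qquad y^{(j+1)}=w+\tau^{j+1}Te_{j+1}.$$
By \eqref{eq:Tperp} and $\Pi T=\mathrm{Id}$, property \eqref{eq:invariant} holds for $j+1$.

\emph{Step 3: the choice of the coefficients.} Order the pairs $(j,i)$ lexicographically. The vectors $b_{j,i}$ are fixed in advance. The sequence $y^{(j)}$ is determined by the coefficients $a_{l,i}$ with $l<j$. So \eqref{eq:choice} asks each coefficient to lie in a coset of $\Z$ that depends only on earlier coefficients. For lists of earlier coefficients that violate \eqref{eq:choice}, we define this coset arbitrarily. By Proposition~\ref{prop:rounding} with $\beta=9m^{3/2}$, the choices can be made so that
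$$\Big\|\sum_{j<n}g^{(j)}\Big\|_\infty\leq36\pi m^{3/2}.$$
Then the final sequence
$$y:=y^{(n)}=\sum_{j=0}^{n-1}g^{(j)}+\sum_{j=0}^n\tau^jTe_j$$
satisfies
\begin{equation}\label{eq:sup}
\|y\|_\infty\leq36\pi m^{3/2}+M_T\varepsilon\leq113.1\,m^{3/2}+\tfrac12\leq\kappa.
\end{equation}

\emph{Step 4: conclusion.} The terms that are added after $z_j$ has been defined are $g^{(l)}$ and $\tau^lTe_l$ with $l>j$. All of them vanish at position $j$. Hence $z_j=(H_iy_{j,i})_{i=1}^m$, and \eqref{eq:sup} gives $z_j\in I$ for all $j<n$. Next, by \eqref{eq:invariant}, \eqref{eq:invisible} and \eqref{eq:Pi},
$$\Pi\sigma^jy=x_j+\sum_{l=j+1}^nA^{l-j}e_l\qquad(0\leq j\leq n).$$
Together with \eqref{eq:sup}, this yields $|x_j|\leq M\kappa+1/(1-\|A\|)=r_0$. Therefore \eqref{eq:preimage} applies at every step, and $x_j=h_{z_j}(x_{j+1})$ for all $j<n$. We have shown that
$$x_0=h_{z_0}\circ\dots\circ h_{z_{n-1}}(x_n)\quad\text{with }z_j\in I\text{ and }x_n\in r_0B.$$
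If $c<1$ is a common Lipschitz constant of the maps $h_z$, then
$$\dist(x_0,K')\leq c^n\max_{x\in r_0B}\dist(x,K').$$
Since $n$ was arbitrary and $K'$ is closed, $x_0\in K'$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:gap}, we have $\udimB K_{\bH}>d-1$, so $K_{\bH}$ is not contained in a hyperplane. In particular, $\bH\neq0$. We may discard the indices $i$ with $H_i=0$, because $k_m$ is increasing in $m$ and stable interior is preserved when maps are added. The set $K_{\bH}$ lies in the span of the remaining vectors $A^jv_i$, so \eqref{eq:span} holds.

By \eqref{eq:gap} and Proposition~\ref{prop:reduction}, a reduced subspace exists. By Proposition~\ref{prop:interior}, the system $\{f_z\}_{z\in I}$ has stable interior. Adding the vector $v=\kappa\sum_iH_iv_i$ to each of its maps gives $\cS_{k_m\bH}$. This operation is conjugation by the translation by $(\mathrm{Id}-A)^{-1}v$, so $\cS_{k_m\bH}$ has stable interior too.
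\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Let $H_i'=\lfloor H_i/k_m\rfloor$. Since $H_i'+1\geq(H_i+1)/k_m$, condition \eqref{eq:threshold} gives $|\lambda|\cdot\#\cS_{\bH'}\geq1$. So the subsystem $\cS_{\bH'}$ has similarity dimension at least $1$, and it has no exact overlaps. By Theorem~\ref{thm:EO}, $\dim_HK_{\bH'}=1$. By Theorem~\ref{thm:main}, $\cS_{k_m\bH'}$ has stable interior. As $\cS_{k_m\bH'}\subset\cS_{\bH}$, the same is true of $\cS_{\bH}$.
\end{proof}

\end{document}
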